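\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Ren}{\operatorname{Ren}}
\newcommand{\mix}{\operatorname{mix}}

\title{Universality in one-dimensional coalescence\\ without hierarchy or initial independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
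We study a coarsening process on the line in which a domain of length $d$ incorporates its right neighbor at a rate that behaves like $d^{-\alpha}$, $0<\alpha<\infty$. Unlike in hierarchical coalescence processes, domains of all lengths are active at all times, and no exact solution is known.

We show that: (i) for \emph{every} stationary and strongly mixing initial configuration, with no condition on moments or on the speed of mixing, the process rescaled by $t^{1/\alpha}$ converges to a self-similar limit which depends only on $\alpha$ and is a renewal process at each time; (ii) for renewal initial laws, possibly of infinite mean, the rescaled domain length converges if and only if a regular variation condition holds. The limit laws tend to those of the hierarchical processes as $\alpha\to\infty$. A by-product is the dynamical scaling hypothesis for Smoluchowski's equation with kernel $x^{-\alpha}+y^{-\alpha}$, for all $\alpha>0$. The proofs combine an order-preserving property of the nonlinear evolution with a coupling which shows that a long-lived domain wall forgets its microscopic surroundings.
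\end{abstract}

\tableofcontents

\section{Introduction}

Droplets condensing on a line and spin chains quenched to low temperature evolve mainly by the merging of adjacent domains. Simulations of such systems suggest that at large times the pattern of domains is statistically self-similar and does not remember how it was prepared (see, e.g., \cite{DGY,BDG,SE}).

Faggionato, Martinelli, Roberto and Toninelli \cite{FMRT} turned this picture into a theorem for hierarchical coalescence processes (HCP). Their result rests on two hypotheses. The first is the \emph{hierarchy}: time is divided into infinitely long epochs, only a narrow range of lengths is active in each epoch, and a newly formed domain stays inactive until a later one. This makes the evolution exactly solvable. The second is \emph{initial independence}: the domain lengths are i.i.d., or a mixture of i.i.d.\ sequences. This makes the mean-field equations exact from the start. Neither hypothesis should be needed if universality is a robust phenomenon.

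In this paper we remove both. We consider the one-sided merging rule associated in \cite{FMRT} with the East model, and let every domain of length $d$ incorporate its right neighbor at rate $\lambda(d)\sim d^{-\alpha}$. There are no epochs, and all lengths compete at all times. Our main result, Theorem \ref{main}, states that:
\begin{itemize}
\item[(a)] the rescaled process has a limit, which depends on the rates only through $\alpha$;
\item[(b)] this limit is the same for all stationary strongly mixing initial configurations.
\end{itemize}
The domain lengths in the limit are independent. So the independence that the mean-field theory assumes is produced by the dynamics itself.

For renewal initial laws we also treat heavy tails. Theorem \ref{renewal} shows that the sufficient condition of \cite{FMRT}, which involves an index $c_0$, is here necessary and sufficient, with $c_0\in(0,1]$. The limit laws form a family $\mu^*_{\alpha,c_0}$, and as $\alpha\to\infty$ their Laplace transforms tend to the HCP formula
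\begin{equation}\label{hcp}
g^{(\infty)}_{c_0}(s)=1-\exp\Big\{-c_0\int_1^\infty\frac{e^{-sx}}{x}\,dx\Big\}.
\end{equation}

Two ideas drive the proofs. The first concerns the equation for the law $\mu_t$ of a domain in the renewal case. The logarithmic transformation which linearizes it in hierarchical and min-driven models \cite{GM,FMRT} no longer does so. We observe that, in the logarithmic variable, infinitesimal perturbations obey a positivity-preserving equation with a conservation law. Hence a random thinning of the initial points has a negligible effect at large scales, as long as the thinned points remain dense at those scales. By the classical theorem of R\'enyi \cite{R} and its heavy-tailed version, a strong thinning turns all initial laws with the same index into the same law.

The second idea deals with correlations. We fix the initial configuration and compare two evolutions in which two different nearby points are kept alive. Their discrepancies remain within a distance of order $t^{1/\alpha}$, and on each scale there is a positive chance that all of them are erased. So what happens to the right of a surviving point does not depend on the initial configuration close to that point. This opens a macroscopic gap between the data relevant to two adjacent domains, and mixing makes these domains asymptotically independent.

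The HCP results have been extended to triple merges in \cite{FRT} and applied to the East model in \cite{FMRT2}. For the mean-field equations in which only the smallest domain is active, convergence to self-similar form is proved in \cite{GM,MNP}. All these works use an exact solution. Universality from renewal initial laws has been conjectured for another one-dimensional model in \cite{LP}. After a time change, our equation for $\mu_t$ is Smoluchowski's coagulation equation with kernel $\lambda(x)+\lambda(y)$. For Smoluchowski's equation, convergence to self-similarity is a long-standing problem \cite{A}. It is understood for the solvable kernels \cite{MP} and for small bounded perturbations of the constant kernel \cite{CT}. For large classes of other kernels self-similar profiles exist \cite{FL,EMR}. They are unique for $2(xy)^{-\alpha}$ \cite{L}, and a partial uniqueness theorem covers $x^{-\alpha}+y^{-\alpha}$ with $\alpha<1$ \cite{CM}. Corollary \ref{smol} gives uniqueness and global convergence for the latter kernels, for every $\alpha>0$.

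\section{Model and results}

We first describe the initial laws and the dynamics. We then state the results, starting from the renewal case.

\subsection{Simple point processes}

A \emph{configuration} is a locally finite set $\xi\subset\bbR$, and a simple point process (SPP) is a random configuration. Convergence of SPPs means convergence in law for the vague topology. \emph{Domains} are the intervals between consecutive points. For $x\in\xi$ we write $d_x$ for the length of the domain on the left of $x$, with $d_x=\infty$ if $x$ is the leftmost point.

If $\nu$ is a probability measure on $(0,\infty)$ with finite mean, $\Ren(\nu)$ denotes the law of the stationary renewal SPP with interval law $\nu$. It is the only stationary, a.s.\ nonempty SPP of finite intensity under whose Palm distribution the domain lengths are i.i.d.\ with law $\nu$ (see \cite{DV} or \cite[Section 2.1]{FMRT}).

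\begin{definition}\label{defmix}
An SPP $\xi$ is called \emph{mixing} if:
\begin{itemize}
\item[(i)] $\xi$ is a.s.\ nonempty, and $\xi+1$ has the same law as $\xi$;
\item[(ii)] $\mix(r):=\sup|\bbP(E\cap F)-\bbP(E)\bbP(F)|$ tends to $0$ as $r\to\infty$. The supremum is over $a\in\bbR$, events $E$ determined by $\xi\cap(-\infty,a]$ and events $F$ determined by $\xi\cap(a+r,\infty)$.
\end{itemize}
\end{definition}

This is Rosenblatt's strong mixing. The definition covers processes on $\bbR$ and on $\bbZ$. Examples are the lattice $\bbZ$ itself, finite-range Gibbs measures on $\{0,1\}^\bbZ$, and all nonempty stationary processes with a finite range of dependence.

\subsection{The coalescence process}\label{secmodel}

Fix $\alpha\in(0,\infty)$ and a continuous function $\lambda:(0,\infty)\to(0,\infty)$ such that:
\begin{itemize}
\item[(A1)] $A^{-1}d^{-\alpha}\le\lambda(d)\le Ad^{-\alpha}$ for some constant $A$ and all $d>0$;
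\item[(A2)] $d^\alpha\lambda(d)\to1$ as $d\to\infty$.
\end{itemize}
If the initial lengths are bounded below, as in \cite{FMRT}, the behavior of $\lambda$ near $0$ is irrelevant. We set $\lambda(\infty)=0$ and
\[
\ell_t=t^{1/\alpha}.
\]
In the \emph{coalescence process} $(\xi_t)_{t\ge0}$ each point $x$ is erased at rate $\lambda(d_x)$, where $d_x$ refers to the current configuration.

To construct it, attach to each $x\in\xi_0$ an independent Poisson process of unit intensity on $(0,\infty)^2$, whose points we call \emph{marks}. A mark $(t,v)$ erases $x$ if $x$ is still present and $v\le\lambda(d_x)$ just before time $t$. Since $d_x$ can only grow, marks with $v>Ad_x(0)^{-\alpha}$ play no role. If $\xi_0$ has a leftmost point, the rule defines the evolution recursively from left to right. Suppose instead that $\limsup_{x\to-\infty}d_x>0$, which holds a.s.\ for a mixing SPP by the ergodic theorem. Then for each $T$ there are a.s.\ points arbitrarily far to the left with no relevant mark before time $T$, and the recursion can start from any of them. We only consider these two kinds of initial configurations.

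For $x\in\xi_0$, let $\xi^x_t$ be the process started from $\xi_0\cap[x,\infty)$ with the same marks. In it the point $x$ is never erased. Let $Y^x_t$ be the first point of $\xi^x_t$ to the right of $x$, or $\infty$ if there is none. The construction gives the following form of the separation effect of \cite[Lemma 3.1]{FMRT}:
\begin{itemize}
\item[(S1)] the evolution in $(-\infty,a]$ depends only on the initial points in $(-\infty,a]$ and on their marks;
\item[(S2)] if $x\in\xi_t$, then $\xi_\s\cap[x,\infty)=\xi^x_\s$ for all $\s\le t$, and $\xi^x$ depends only on the initial points in $[x,\infty)$ and on the marks in $(x,\infty)$.
\end{itemize}

For $L>0$, the rescaled process $L^{-1}\xi_{tL^\alpha}$ is a coalescence process with rates
\[
\lambda_L(d)=L^\alpha\lambda(Ld).
\]
These satisfy (A1) with the same $A$, and converge to $d^{-\alpha}$ locally uniformly as $L\to\infty$.

\subsection{Renewal initial laws}

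Let $\mu$ be a probability measure on $(0,\infty)$. Start the process from $\{0=x_0<x_1<\cdots\}$, where the increments are i.i.d.\ with law $\mu$, and let $\mu_t$ be the law of $Y^0_t$. Set
\[
G(s,t)=\int e^{-sx}\mu_t(dx),\qquad u(s,t)=1-G(s,t),\qquad \Lambda(s,t)=\int e^{-sx}\lambda(x)\mu_t(dx).
\]

\begin{Proposition}[Renewal property]\label{propren}
For every $t$, $\mu_t$ is a probability measure on $(0,\infty)$, and the domain lengths of $\xi_t$ are i.i.d.\ with law $\mu_t$. If $\int\lambda\,d\mu<\infty$, then
\begin{equation}\label{eq}
\partial_t\mu_t=-\lambda\mu_t+(\lambda\mu_t)*\mu_t,\qquad\text{equivalently}\qquad \partial_tG=-(1-G)\Lambda,
\end{equation}
in time-integrated form. Moreover, $(\mu_t)$ is the only family of probability measures on $(0,\infty)$ which starts from $\mu$, solves \eqref{eq} and has $\int\lambda\,d\mu_t$ locally bounded.
\end{Proposition}

Equation \eqref{eq} appears in \cite[Remark 2.16]{FMRT}, for domains which may merge on either side with total rate $\lambda$. It is integrated there by means of the hierarchy. To describe its behavior without the hierarchy we use the condition of \cite[Lemma 2.17]{FMRT},
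\begin{equation}\label{cond}
\lim_{s\downarrow0}\frac{s\,\partial_su(s,0)}{u(s,0)}=c_0 .
\end{equation}
It holds with $c_0=1$ if $\mu$ has finite mean, and with $c_0\in(0,1)$ if the tail of $\mu$ is regularly varying with index $-c_0$. Since $u(\cdot,0)$ is concave, \eqref{cond} is equivalent to the regular variation of $u(\cdot,0)$ at $0$ with index $c_0$ \cite{BGT}.

\begin{Theorem}[Scaling limit of the interval law]\label{renewal}
For $c_0\in(0,1]$ there is a probability measure $\mu^*=\mu^*_{\alpha,c_0}$ on $(0,\infty)$, depending only on $\alpha$ and $c_0$, with the following properties. We write $\mu^*_t$ for its image under $x\mapsto\ell_tx$, and $g$ for its Laplace transform.
\begin{itemize}
\item[(i)] Assume {\rm(A1)}, {\rm(A2)} and $\int\lambda\,d\mu<\infty$. The law of $Y^0_t/\ell_t$ converges weakly to a probability measure as $t\to\infty$ if and only if \eqref{cond} holds for some $c_0\in(0,1]$. The limit is then $\mu^*_{\alpha,c_0}$.
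\item[(ii)] The family $(\mu^*_t)_{t>0}$ solves \eqref{eq} with $\lambda(x)=x^{-\alpha}$. There is $n_*=n_*(\alpha,c_0)\in(0,\infty)$ such that $1-g(s)\sim s^{c_0}/n_*$ as $s\downarrow0$. Moreover,
\begin{equation}\label{rep}
g(s)=1-\exp\Big\{-\int e^{-sx}m^*(dx)\Big\},\qquad
m^*(dx)=c_0\frac{dx}{x}-x^{-\alpha}\int_0^1\mu^*_\s(dx)\,d\s\ \ge0 .
\end{equation}
\item[(iii)] As $\alpha\to\infty$, $g$ converges pointwise to the function $g^{(\infty)}_{c_0}$ of \eqref{hcp}.
\end{itemize}
\end{Theorem}

Proposition \ref{propren} is proved in Section \ref{secapriori}, and Theorem \ref{renewal} in Section \ref{secthin}.

\subsection{Mixing initial laws}

We now come to the main result. Here $\mu^*_t$ and $n_*$ refer to $c_0=1$, so that $\mu^*$ has mean $1/n_*$.

\begin{Theorem}[Universality]\label{main}
Assume {\rm(A1)} and {\rm(A2)}, and let $\xi_0$ be any mixing SPP. Then, as $t\to\infty$,
\[
t^{-1/\alpha}\xi_t\ \longrightarrow\ \Ren(\mu^*_{\alpha,1})\quad\text{in law},\qquad\text{and}\qquad t^{1/\alpha}\,\bbE|\xi_t\cap(0,1]|\longrightarrow n_* .
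\]
More generally, for $0<t_1<\dots<t_k$, the vector $(L^{-1}\xi_{t_iL^\alpha})_{i\le k}$ converges in law as $L\to\infty$. The limit is given by the coalescence process with rates $d^{-\alpha}$ which has law $\Ren(\mu^*_{t_1})$ at time $t_1$.
\end{Theorem}

The proof occupies Sections \ref{secmemory} and \ref{secmain}.

\begin{remark}
The limit retains nothing of the initial law, not even its density. The fraction of the points present at time $t$ which survive until time $bt$, $b>1$, measured by the ratio of the densities, tends to $b^{-1/\alpha}$. This is the usual form of aging.
\end{remark}

\begin{remark}
Theorem \ref{renewal} is a statement about equation \eqref{eq}, whereas the proof of Theorem \ref{main} uses the one-sided merging rule through (S1). We do not prove it for two-sided rules. We also do not know whether mixing can be weakened to ergodicity.
\end{remark}

\subsection{Smoluchowski's equation}

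Let $K(x,y)=\lambda(x)+\lambda(y)$. A solution of Smoluchowski's equation is here a family $(f_\theta)_{\theta\ge0}$ of measures on $(0,\infty)$, with $\int(1+\lambda)\,df_\theta$ locally bounded, such that for all $s>0$
\begin{equation}\label{smoleq}
\partial_\theta\int(1-e^{-sx})f_\theta(dx)=-\frac12\iint K(x,y)(1-e^{-sx})(1-e^{-sy})f_\theta(dx)f_\theta(dy)
\end{equation}
in time-integrated form. We write $|f_\theta|=f_\theta((0,\infty))$. A change of the time unit allows us to assume $|f_0|=1$. A solution is \emph{self-similar} if the measures $f_\theta/|f_\theta|$ are dilations of a single law, called its profile.

\begin{Corollary}[Dynamical scaling]\label{smol}
Let $f_0=\mu$ be as in Theorem \ref{renewal}, and assume \eqref{cond} with $c_0\in(0,1]$. Then \eqref{smoleq} has a unique solution. There is a function $r(\theta)$, regularly varying with index $1/(\alpha+c_0)$, such that the image of $f_\theta/|f_\theta|$ under $x\mapsto x/r(\theta)$ converges weakly to $\mu^*_{\alpha,c_0}$ as $\theta\to\infty$. If $\mu$ has finite mean $m$, then
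\[
r(\theta)\sim\big((1+1/\alpha)\,n_*m\theta\big)^{1/(1+\alpha)},\qquad |f_\theta|\sim n_*m/r(\theta).
\]
For $K=x^{-\alpha}+y^{-\alpha}$, each $\mu^*_{\alpha,c_0}$ is a self-similar profile, and $\mu^*_{\alpha,1}$ is, up to dilation, the only one with finite mean.
\end{Corollary}

The proof is in Appendix \ref{appsmol}. In what follows, $c$ and $C$ denote positive constants which depend only on $\alpha$ and $A$, and on any parameter shown as a subscript.

\section{Renewal property and a priori bounds}\label{secapriori}

\subsection{Proof of Proposition \ref{propren}}

For $\mathbf d=(d_1,\dots,d_n)$ put $x_j=d_1+\dots+d_j$. Let $q_t(\mathbf d)$ be the probability that the process started from $\{0,x_1,\dots,x_n\}$ equals $\{0,x_n\}$ at time $t$. By (S1),
\begin{equation}\label{series}
\mu_t=\sum_{n\ge1}\mu_t^{[n]},\qquad \mu^{[n]}_t=\int q_t(\mathbf d)\,\delta_{x_n}\,\mu^{\otimes n}(d\mathbf d).
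\end{equation}
Almost surely some point $x_n$, $n\ge1$, has no relevant mark before time $t$, so $\mu_t$ has mass one. By (S2), given that $x_n$ is the first surviving point and given $d_1,\dots,d_n$, the configuration seen from $x_n$ is a copy of $\xi_t$. This is the renewal property.

The finite chain enters the state $\{0,x_n\}$ only from the states $\{0,x_j,x_n\}$, whose probabilities factorize by (S2). Thus
\[
\partial_tq_t(\mathbf d)=-\lambda(x_n)q_t(\mathbf d)+\sum_{j=1}^{n-1}\lambda(x_j)\,q_t(d_1,\dots,d_j)\,q_t(d_{j+1},\dots,d_n).
\]
Since $Y^0_t\ge x_1$, (A1) gives $\int\lambda\,d\mu_t\le A^2\int\lambda\,d\mu$. We may therefore integrate and sum over $n$, obtaining \eqref{eq}. The same argument works for any bounded continuous rate function.

Let $(\nu_t)$ be another solution. Duhamel's formula gives
\[
\nu_t=e^{-t\lambda}\mu+\int_0^te^{-(t-\s)\lambda}\big((\lambda\nu_\s)*\nu_\s\big)\,d\s .
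\]
In the same way $\mu_t^{[1]}=e^{-t\lambda}\mu$ and, for $n\ge2$, $\mu^{[n]}_t=\int_0^te^{-(t-\s)\lambda}\sum_{j<n}(\lambda\mu^{[j]}_\s)*\mu^{[n-j]}_\s\,d\s$. By induction on $k$, $\sum_{n\le k}\mu_t^{[n]}\le\nu_t$. Hence $\mu_t\le\nu_t$, and both measures have mass one. \qed

\subsection{Short and long domains}

In this subsection $\xi_0$ is deterministic and only (A1) is assumed. Let $\cG_a$ be the $\s$-algebra generated by the marks of the points in $(-\infty,a]$. Given $\cG_a$, the points in a bounded interval $(a,b]$ evolve as a finite, time-inhomogeneous Markov chain. The first lemma is the familiar argument for coming down from infinity.

\begin{Lemma}\label{short}
Let $t,r,R>0$.
\begin{itemize}
\item[(i)] If $z\le a$ is $\cG_a$-measurable, then on the event $\{z\in\xi_t\}$
\[
\bbP\big(\xi_t\cap(a,z+r]\ne\varnothing\,\big|\,\cG_a\big)\le Ce^{-ct/r^\alpha}.
\]
\item[(ii)] For $x\in\xi_0$ and $k>0$,
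\[
\bbP(Y^x_t-x\le r)\le Ce^{-ct/r^\alpha},\qquad \bbE\big[(Y^x_t-x)^{-k}\big]\le C_k\ell_t^{-k}.
\]
\item[(iii)] With $I=\xi_t\cap(a,a+R]$,
\[
\bbE\big[|I|^2\,\big|\,\cG_a\big]\le C(1+R/\ell_t)^2,\qquad
\bbE\Big[\sum_{y\in I}d_y^{-2\alpha}\,\Big|\,\cG_a\Big]\le C(1+R/\ell_t)\,\ell_t^{-2\alpha}.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
While $z$ is present and $(a,z+r]$ contains $n\ge1$ points, their left domains have total length at most $r$. By convexity their total rate is at least $A^{-1}n^{1+\alpha}r^{-\alpha}$. So the time needed to erase them all is dominated by $Ar^\alpha\sum_{n\ge1}n^{-1-\alpha}E_n$, with independent standard exponentials $E_n$. The last sum has a finite exponential moment, and (i) follows. Applying (i) to $\xi^x$ with $z=a=x$ gives (ii).

Let $y_1<y_2<\cdots$ be the points of $\xi_t$ in $(a,\infty)$. By (S1), (S2) and (ii), given $\cG_a$ and $y_1,\dots,y_j$, the increment $y_{j+1}-y_j$ exceeds $c\ell_t$ with probability at least $1/2$. This gives the first bound in (iii). Under the same conditioning $(y_{j+1}-y_j)^{-2\alpha}$ has mean at most $C\ell_t^{-2\alpha}$. The same bound holds for $d_{y_1}^{-2\alpha}$, by (i) with $z$ the last point of $\xi_t$ in $(-\infty,a]$. Summing gives the second bound.
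\end{proof}

\begin{Lemma}\label{long}
Suppose that every interval of length $h$ contained in $(a,a+R]$ meets $\xi_0$. Then
\[
\bbP\big(\xi_t\cap(a,a+R]=\varnothing\,\big|\,\cG_a\big)\le2\exp\{-cR/(\ell_t+h)\}.
\]
\end{Lemma}

\begin{proof}
It suffices to bound the probability by $1/2$ when $R\ge C(\ell_t+h)$. The general case then follows by cutting the interval into pieces and conditioning successively from the left. All expectations below are conditional on $\cG_a$.

The points of $\xi_\s$ cut $(a,a+R]$ into pieces. Let $S_\s$ be the sum of their squared lengths, so that $S_0\le hR$, and $S_t=R^2$ if the interval is empty at time $t$. If the pieces adjacent to a point $y$ have lengths $e^-_y\le d_y$ and $e^+_y$, erasing $y$ increases $S$ by $2e^-_ye^+_y$. By the Cauchy--Schwarz inequality,
\[
\frac{d}{d\s}\bbE S_\s\le2A\,(\bbE S_\s)^{1/2}\Big(\bbE\sum_y(e^-_y)^2d_y^{-2\alpha}\Big)^{1/2}.
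\]
If $d_y<\ell_\s$, the summand is at most $\ell_\s^2d_y^{-2\alpha}$. Otherwise it is at most $e^-_y(R^{1-2\alpha}+\ell_\s^{1-2\alpha})$, as one sees by treating $\alpha\le1/2$ and $\alpha>1/2$ separately. By Lemma \ref{short}(iii), for $\s\le t$ the last expectation is thus at most $C(R\ell_\s^{1-2\alpha}+R^{2-2\alpha})$. Integrating,
\[
\frac{(\bbE S_t)^{1/2}}{R}\le\Big(\frac hR\Big)^{1/2}+C\Big(\frac{\ell_t}R\Big)^{1/2}+C\Big(\frac{\ell_t}{R}\Big)^{\alpha}.
\]
Markov's inequality concludes the proof.
\end{proof}

\section{Thinning and the interval law: Proof of Theorem \ref{renewal}}\label{secthin}

We first state the two main steps, and prove them afterwards. In both, the evolution $\mu\mapsto\mu_t$ is the one defined by \eqref{series}, so $\int\lambda\,d\mu$ need not be finite.

Fix $p\in(0,1]$ and keep each initial point other than $0$ with probability $p$, independently. The result is a renewal configuration whose interval law $\mu^p$ has Laplace transform
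\begin{equation}\label{thinned}
G^p(s,0)=\frac{p(1-u_0(s))}{p+(1-p)u_0(s)},\qquad u_0=u(\cdot,0).
\end{equation}
Let $\mu^p_t$ be its evolution and $G^p(s,t)$ the Laplace transform of $\mu_t^p$. Define the positive measure $\chi_p=\int_p^1\mu^{p'}dp'/p'$. By \eqref{thinned},
\begin{equation}\label{chi}
\hat\chi_p(s):=\int e^{-sx}\chi_p(dx)=-\log\big(p+(1-p)u_0(s)\big).
\end{equation}

\begin{Proposition}[Thinning inequality]\label{thin}
Under {\rm(A1)}, for all $s,t>0$,
\begin{equation}\label{key}
0\le\int_0^t\big(G(s,\s)-G^p(s,\s)\big)\,d\s\le\int\frac{e^{-sx}}{\lambda(x)}\,\chi_p(dx).
\end{equation}
\end{Proposition}

The right-hand side depends only on the initial law, and the weight $1/\lambda$ makes it small when $\mu^p$ lives on short lengths. This leads to the following statement, which will also be used for Theorem \ref{main}.

\begin{Proposition}\label{conv}
For $c_0\in(0,1]$ there is a probability measure $\mu^*_{\alpha,c_0}$ on $(0,\infty)$ with the following property. Let $\lambda_n$ be continuous rates which satisfy {\rm(A1)} with a common $A$ and converge to $x^{-\alpha}$ locally uniformly. Let $\mu^{(n)}$ be probability measures on $(0,\infty)$ such that $u_n(s)=\int(1-e^{-sx})\mu^{(n)}(dx)$ satisfies
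\begin{equation}\label{dense}
u_n(1)\to0,\qquad u_n(s)/u_n(1)\to s^{c_0}\quad\text{for all }s>0 .
\end{equation}
Then the evolution $\mu^{(n)}_t$ with rates $\lambda_n$ converges weakly to $\mu^*_t$ for every $t>0$.
\end{Proposition}

\subsection{Proof of Proposition \ref{thin}}

We first replace $\lambda$ by $\lambda\wedge b$, with $b<\infty$, and keep the notation $\lambda$. For $s>0$ let $\cM_s$ be the commutative convolution algebra of signed measures on $[0,\infty)$ with norm $\int e^{-sx}|\cdot|(dx)$.

The measure $\mu^p_t$ is given by the series \eqref{series} with the original $\mu$, if $q_t$ is replaced by the probability $q^p_t$ of the same event after the thinning. For $n$ points, $|\partial_p^i\partial_t^jq^p_t|\le(2n)^{i+j}b^j$, and $\mu^{*n}$ has norm $G(s,0)^n$ with $G(s,0)<1$. Hence $(t,p)\mapsto\mu^p_t$ is a smooth map into $\cM_s$, for every $s>0$. Its norm is $G^p(s,t)<1$, so we may define
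\[
m^p_t=-\log(\delta_0-\mu^p_t)=\sum_{k\ge1}\frac{(\mu^p_t)^{*k}}{k},\qquad w_t=p\,\partial_pm^p_t .
\]
By the chain rule and \eqref{eq},
\[
\partial_tm^p_t=-\lambda\mu^p_t,\qquad p\,\partial_p\mu^p_t=w_t-w_t*\mu^p_t .
\]
Differentiating the first identity in $p$, we obtain
\begin{equation}\label{lin}
\partial_tw_t=-\lambda\,p\,\partial_p\mu^p_t=-\lambda w_t+\lambda\,(w_t*\mu^p_t).
\end{equation}
The Laplace transform of $w_0$ is $-p\,\partial_p\log(1-G^p(s,0))$, which equals $G^p(s,0)$ by \eqref{thinned}. Thus $w_0=\mu^p$. In Duhamel form, \eqref{lin} reads
\[
w_t=e^{-t\lambda}w_0+\int_0^te^{-(t-\s)\lambda}\lambda\,(w_\s*\mu^p_\s)\,d\s .
\]
Picard iteration converges in $\cM_s$ and preserves positivity, so $w_t\ge0$.

It follows that $p\,\partial_pG^p(s,t)=(1-G^p(s,t))\int e^{-sx}w_t(dx)\ge0$. Next, $e^{-sx}/\lambda(x)\le C_{s,b}\,e^{-sx/2}$, so we may integrate \eqref{lin} against this function:
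\[
\int_0^tp\,\partial_pG^p(s,\s)\,d\s=\int\frac{e^{-sx}}{\lambda(x)}(w_0-w_t)(dx)\le\int\frac{e^{-sx}}{\lambda(x)}\mu^p(dx).
\]
Integration with respect to $dp/p$ gives \eqref{key} for the truncated rates. Finally let $b\to\infty$, using dominated convergence in \eqref{series} and on the right-hand side of \eqref{key}. \qed

\subsection{Proof of Proposition \ref{conv}}

Let $G_n(s,t)$ be the Laplace transform of $\mu^{(n)}_t$, and let $H_n(s,t)=\int_0^tG_n(s,\s)\,d\s$. Fix $R\ge1$ and thin $\mu^{(n)}$ with $p=Ru_n(1)$, which is smaller than $1$ for large $n$. Put $a=\min(\alpha,1)/2$.

\emph{The error due to thinning.} By (A1), $e^{-sx}/\lambda_n(x)\le C_sx^ae^{-sx/2}$. Also, $x^a$ is a constant multiple of $\int_0^\infty(1-e^{-rx})r^{-1-a}dr$. So the right-hand side of \eqref{key} is at most
\[
C_s\int_0^\infty\big(\hat\chi_p(s/2)-\hat\chi_p(s/2+r)\big)\frac{dr}{r^{1+a}} .
\]
The function $u_n$ is increasing and concave and vanishes at $0$. Hence $u_n(s/2+r)-u_n(s/2)\le C_sr\,u_n(1)$. By \eqref{chi}, the difference in the integrand is then at most $\log(1+C_sr/R)$. We conclude that
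\begin{equation}\label{err}
0\le H_n(s,t)-\int_0^tG^p_n(s,\s)\,d\s\le C_sR^{-a}.
\end{equation}

\emph{The thinned evolution.} By \eqref{thinned} and \eqref{dense}, the thinned initial laws converge weakly to the law on $(0,\infty)$ with Laplace transform $R/(R+s^{c_0})$. Let $\bar G_R(s,t)$ be the Laplace transform of the evolution of this law with rates $x^{-\alpha}$.

Apply \eqref{series} to the thinned laws. For $k$ points, $q_t(\mathbf d)$ is a continuous function of finitely many rates, bounded by one. So it converges locally uniformly on $(0,\infty)^k$ to its analog for $x^{-\alpha}$. The Laplace transform of the $k$th term is at most $G_n^p(s,0)^k$, which is summable uniformly in large $n$. Therefore $G^p_n(s,t)\to\bar G_R(s,t)$.

Letting $n\to\infty$ and then $R\to\infty$ in \eqref{err}, we find
\begin{equation}\label{H}
H_n(s,t)\longrightarrow H(s,t):=\lim_{R\to\infty}\int_0^t\bar G_R(s,\s)\,d\s,\qquad H(s,t)\ge\int_0^t\bar G_R(s,\s)\,d\s .
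\end{equation}
The function $H$ depends only on $\alpha$ and $c_0$.

\emph{Identification of the limit.} Multiplying lengths by a constant $b$ and times by $b^\alpha$ preserves the hypotheses. Hence $H(s,t)=tH(s\ell_t,1)$. The function $H(\cdot,1)$ is a limit of Laplace transforms of probability measures, so it is smooth, and $H$ is smooth in $t$. Since $Y^0_t$ is nondecreasing in $t$, the functions $H_n(s,\cdot)$ are concave. Their derivatives therefore converge:
\[
G_n(s,t)\longrightarrow\partial_tH(s,t)=g(s\ell_t)
\]
for some function $g$. It is the Laplace transform of a measure $\mu^*$ on $[0,\infty)$ of mass $g(0+)\le1$. Dividing the inequality in \eqref{H} by $t$ and letting $t\downarrow0$ gives $g(0+)\ge R/(R+s^{c_0})$ for every $R$. So $\mu^*$ is a probability measure. By Lemma \ref{short}(ii) it has no atom at $0$. \qed

\subsection{Proof of Theorem \ref{renewal}}

Let $\mu^L_\s$ be the law of $L^{-1}Y^0_{\s L^\alpha}$. It is the evolution of $\mu_0^L$ with rates $\lambda_L$. If \eqref{cond} holds with $c_0\in(0,1]$, the functions $u_0(s/L)$ satisfy \eqref{dense} as $L\to\infty$. Proposition \ref{conv} then gives the sufficiency in (i).

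Conversely, suppose that $\mu^L_1$ converges weakly to a probability measure $\varpi$, with Laplace transform $g$. Then $\mu^L_\s$ converges to the dilation $\varpi_\s$ of $\varpi$ by $\ell_\s$, for every $\s>0$. By Lemma \ref{short}(ii), $\varpi$ has no atom at $0$, and the functions $\lambda_L$ are uniformly integrable with respect to $\mu^L_\s$, with integral at most $C/\s$. Passing to the limit in \eqref{eq} shows that $(\varpi_\s)_{\s>0}$ solves \eqref{eq} with rates $x^{-\alpha}$.

Define
\begin{equation}\label{N}
N(t)=\exp\Big\{-\int_0^t\Lambda(0,\s)\,d\s\Big\}.
\end{equation}
By \eqref{eq}, $u(s,t)=u_0(s)\exp\int_0^t\Lambda(s,\s)\,d\s$. Hence
\[
\frac{u_0(s/L)}{N(L^\alpha)}=u(s/L,L^\alpha)\,e^{\Xi_L(s)},\qquad
\Xi_L(s)=\int_0^1d\s\int(1-e^{-sx})\lambda_L(x)\,\mu^L_\s(dx).
\]
With $a=\min(\alpha,1)/2$ we have $1-e^{-sx}\le(sx)^a$. By Lemma \ref{short}(ii), the inner integral is at most $Cs^a\s^{a/\alpha-1}$. Dominated convergence gives
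\[
\Xi_L(s)\longrightarrow\Xi(s)=\int_0^1d\s\int(1-e^{-sx})x^{-\alpha}\varpi_\s(dx)\le Cs^a .
\]
Thus $u_0(s/L)/N(L^\alpha)$ converges to $(1-g(s))e^{\Xi(s)}\in(0,\infty)$ for every $s>0$. It follows that $u_0$ is regularly varying at $0$, say with index $c_0$, and that for some $n_*\in(0,\infty)$
\begin{equation}\label{profile}
(1-g(s))\,e^{\Xi(s)}=s^{c_0}/n_*,\qquad N(t)\sim n_*\,u_0(1/\ell_t)\quad\text{as }t\to\infty .
\end{equation}
Concavity gives $c_0\le1$. The left-hand side of the first identity vanishes as $s\downarrow0$, so $c_0>0$. This completes the proof of (i).

Every $c_0\in(0,1]$ arises from some $\mu$ supported in $[1,\infty)$, so the preceding argument applies to each $\varpi=\mu^*_{\alpha,c_0}$. It gives the first two claims of (ii). Let $m^*=\sum_k(\mu^*)^{*k}/k$, whose Laplace transform is $-\log(1-g)$. Taking the logarithmic derivative in \eqref{profile}, we get
\[
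\int e^{-sx}x\,m^*(dx)=\frac{c_0}{s}-\int_0^1d\s\int e^{-sx}x^{1-\alpha}\mu^*_\s(dx),
\]
which is \eqref{rep}.

For (iii), note that \eqref{rep} gives $0\le m^*\le c_0\,dx/x$. If $r>1$, these two measures differ on $[r,\infty)$ by a measure of mass at most $r^{-\alpha}$. If $r<1$, then \eqref{rep} and the monotonicity of $\mu^*_\s((0,r])$ in $\s$ give $\mu^*((0,r])\le c_0r^\alpha/\alpha$. Hence $m^*((0,r])\le-\log(1-\mu^*((0,r]))\to0$ as $\alpha\to\infty$. So $\int e^{-sx}m^*(dx)$ tends to $c_0\int_1^\infty e^{-sx}dx/x$. \qed

\section{Loss of memory at a surviving point}\label{secmemory}

In this section the initial configuration is deterministic and has no regularity apart from being dense. We show that the exact position of the point which is kept alive, and with it the initial configuration near that point, is eventually forgotten.

\begin{Proposition}\label{memory}
Fix $t,\e>0$. The following holds for all $\delta$ smaller than a constant depending only on $\alpha,A,t,\e$. Suppose that:
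\begin{itemize}
\item[(a)] $\lambda$ satisfies {\rm(A1)}, and $|d^\alpha\lambda(d)-1|\le\delta$ for $d\ge\delta$;
\item[(b)] $x<x'\le x+\delta$ are points of $\xi_0$, and every interval of length $\delta$ in $[x,\infty)$ meets $\xi_0$.
\end{itemize}
Then
\[
\bbP\big(\xi^x_t\setminus\{x\}=\xi^{x'}_t\setminus\{x'\}\big)\ge1-\e .
\]
\end{Proposition}

Recall that $\xi^x$ and $\xi^{x'}$ use the same marks. Call a point $z>x'$ \emph{common} at time $\s$ if it belongs to both $\xi^x_\s$ and $\xi^{x'}_\s$. By (S2), the two configurations agree to the right of a common point. Let $E_\s(K)$ be the event that at time $\s$ there is a common point in $(x',x'+K\ell_\s]$ whose left domain has length at least $\ell_\s/K$ in both configurations.

\begin{Lemma}\label{front}
In the setting of Proposition \ref{memory}, if $\ell_\s\ge\delta$ and $K\ge2$, then
\[
\bbP\big(E_\s(K)^c\big)\le C(K^{-1}+K^{-\alpha}).
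\]
\end{Lemma}

We postpone the proof of the lemma and first derive the proposition from it.

\subsection{Proof of Proposition \ref{memory}}

Say that the two processes are \emph{coupled} at time $\s$ if $\xi^x_\s\setminus\{x\}=\xi^{x'}_\s\setminus\{x'\}$. We show that they are likely to be coupled at some time in $[\s_0,t]$, where $\ell_{\s_0}=\sqrt\delta$, and that they are then likely to stay coupled.

\emph{One attempt.} Fix $K\ge2$ and $\s\ge\s_0$. Condition on the history up to time $\s$, assume $E_\s(K)$, and let $z$ be the first point as in its definition. Note that $z-x\le(K+1)\ell_\s$. By the Markov property and Lemma \ref{short}(i), there is $B=B(K)>1$ such that, with probability at least $1/2$, both
\[
\xi^x_{B\s}\cap(x,z)=\varnothing\qquad\text{and}\qquad\xi^{x'}_{B\s}\cap(x',z)=\varnothing .
\]
This event depends only on marks of points to the left of $z$. Independently, with probability $\exp\{-AK^\alpha(B-1)\}$, the point $z$ has no mark in $[\s,B\s]\times(0,A(\ell_\s/K)^{-\alpha}]$, and then it survives in both processes. If both events occur, the processes are coupled at time $B\s$. So on $E_\s(K)$ this has conditional probability at least some $\pi(K)>0$.

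\emph{Repeated attempts.} Let $\s_k=B^k\s_0$, and let $n$ be the largest integer with $\s_n\le t$. For fixed $K$, $n\to\infty$ as $\delta\to0$. By Lemma \ref{front} and Markov's inequality, the probability that more than $n/2$ of the events $E_{\s_k}(K)$, $0\le k<n$, fail is at most $C(K^{-1}+K^{-\alpha})$. Hence the probability that the processes are coupled at none of the times $\s_1,\dots,\s_n$ is at most
\begin{equation}\label{fail}
C(K^{-1}+K^{-\alpha})+(1-\pi(K))^{n/2}.
\end{equation}

\emph{Staying coupled.} While the processes are coupled, all points have the same rate in both, except for the first one, $Y_\s=Y^{x'}_\s$. So they can separate only through a mark $(\s,v)$ of $Y_{\s-}$ with $v$ between $\lambda(Y_{\s-}-x)$ and $\lambda(Y_{\s-}-x')$. Assumption (a) implies
\[
|\lambda(d+e)-\lambda(d)|\le C\delta\,(d^{-\alpha}+d^{-\alpha-1})\qquad\text{for }d>0,\ 0\le e\le\delta ,
\]
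where for $d<\delta$ we have used only (A1). By Lemma \ref{short}(ii), the expected number of such marks during $[\s_0,t]$ is at most
\begin{equation}\label{sep}
C\delta\int_{\s_0}^t\big(\s^{-1}+\s^{-1-1/\alpha}\big)\,d\s\le C\delta\log(t/\s_0)+C\sqrt\delta .
\end{equation}
Choosing first $K$ large and then $\delta$ small makes the sum of \eqref{fail} and \eqref{sep} smaller than $\e$. \qed

\subsection{Proof of Lemma \ref{front}}

Put $R=K\ell_\s$ and restrict both processes to $(-\infty,x'+R]$. By (S1) the pair is a finite Markov chain. At time $\tau\le\s$, let $D_\tau$ be the maximum of $x'$ and of the points at which the two restricted configurations differ. Let $Z_\tau$ be the first common point, if there is one, and set
\[
J_\tau=Z_\tau-D_\tau,\qquad \Gamma_\tau=J_\tau^{-\alpha},
\]
with $\Gamma_\tau=0$ if there is no common point. We have $J_\tau>0$, and neither process has points between $D_\tau$ and $Z_\tau$. Since $D_\tau$ belongs to one of the processes, $J_\tau$ is the smaller of the two lengths of the left domain of $Z_\tau$. Therefore $Z_\tau$ is erased in at least one process at a rate between $\Gamma_\tau/A$ and $A\Gamma_\tau$.

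\emph{The gap at the front.} When $Z_\tau=z$ is erased in at least one process, the new value of $\Gamma$ is at most $(Y^z_\tau-z)^{-\alpha}$. No other transition increases $\Gamma$. The event $\{Z_\tau=z\}$ and the value of $\Gamma_\tau$ on it are determined by the marks in $(-\infty,z]$, whereas $Y^z_\tau$ is independent of these marks. By Lemma \ref{short}(ii) and Jensen's inequality,
\[
\frac d{d\tau}\bbE\Gamma_\tau\le-\frac1A(\bbE\Gamma_\tau)^2+\frac C\tau\,\bbE\Gamma_\tau .
\]
The function $y(\tau)=\tau\,\bbE\Gamma_\tau$ vanishes at $0$ and satisfies $\tau y'\le(C+1)y-y^2/A$. Hence
\begin{equation}\label{Gamma}
\bbE\Gamma_\tau\le C/\tau .
\end{equation}

\emph{The speed of the front.} $D_\tau$ increases only when $Z_\tau$ is erased in exactly one process, and then it increases by $J_\tau$. So
\[
\frac d{d\tau}\bbE D_\tau\le A\,\bbE\big[J_\tau^{1-\alpha};\ Z_\tau\text{ exists}\big].
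\]
If $\alpha\le1$, the expectation is at most $R^{1-\alpha}$. If $\alpha>1$, it is at most $C\tau^{1/\alpha-1}$, by Jensen's inequality and \eqref{Gamma}. Since $D_0=x'$, in both cases
\[
\bbE[D_\s-x']\le C(\s R^{1-\alpha}+\ell_\s)=CR\,(K^{-\alpha}+K^{-1}).
\]

\emph{Conclusion.} The event $D_\s>x'+R/2$ thus has probability at most $C(K^{-\alpha}+K^{-1})$. By Lemma \ref{long}, $\xi^{x'}_\s$ misses $(x'+R/2,x'+R]$ with probability at most $2e^{-cK}$. Outside these two events $Z_\s$ exists. Finally, by \eqref{Gamma}, the probability that it exists and $J_\s<\ell_\s/K$ is at most $CK^{-\alpha}$. \qed

\section{Mixing initial laws: Proof of Theorem \ref{main}}\label{secmain}

Throughout this section we work with the rescaled process $\zeta^L_t=L^{-1}\xi_{tL^\alpha}$. Its rates are $\lambda_L$, its initial configuration is $\omega=\xi_0/L$, and the notation $Y^x_t$ now refers to it. We write $\bbE^\omega$ for the expectation over the marks, and $\bbE$ for the total expectation.

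By Definition \ref{defmix}(i), $\bbP(\xi_0\cap(0,r]=\varnothing)\to0$ as $r\to\infty$. A union bound then gives, for fixed $h,K>0$,
\begin{equation}\label{good}
\bbP\big(\text{every interval of length $h$ in $[-K,K]$ meets }\omega\big)\longrightarrow1\qquad\text{as }L\to\infty .
\end{equation}
Let $x(a)$ be the first point of $\omega$ in $(a,\infty)$, and put $x_0=x(0)$. Let $\nu^L_t$ be the law of $Y^{x_0}_t-x_0$, averaged over $\omega$. By invariance, $Y^{x(a)}_t-x(a)$ has the same law for every $a\in L^{-1}\bbZ$.

\subsection{Asymptotic independence of adjacent domains}

\begin{Lemma}\label{factor}
Fix $t,K>0$ and a continuous function $\varphi$ on $[0,\infty]$ with $\varphi(\infty)=0$. For each $L$, let $W_x$, $x\in\omega\cap[-K,K]$, be random variables such that $W_x$ is determined by the initial points and the marks in $(-\infty,x]$. Assume that $\sum_x\bbE^\omega|W_x|\le M$, with $M$ independent of $L$ and $\omega$. Then
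\begin{equation}\label{fact}
\bbE\sum_xW_x\,\varphi(Y^x_t-x)-\nu^L_t(\varphi)\,\bbE\sum_xW_x\longrightarrow0\qquad\text{as }L\to\infty .
\end{equation}
\end{Lemma}

\begin{proof}
By uniform approximation we may assume that $\varphi$ vanishes outside $[0,K']$. Set $\Phi(x)=\bbE^\omega\varphi(Y^x_t-x)$. By (S2), the first term in \eqref{fact} equals $\bbE\sum_x\Phi(x)\,\bbE^\omega W_x$.

Fix $\e>0$, and take $\delta\in(0,1)$ so small that Proposition \ref{memory} applies and $\varphi$ oscillates by at most $\e$ on intervals of length $\delta$. Partition $[-K,K]$ into finitely many intervals $I_j$ of length at most $\delta/4$. For large $L$ choose $a_j\in L^{-1}\bbZ$ with $\delta/4\le a_j-\sup I_j\le\delta/2$.

Suppose that every interval of length $\delta/4$ in $[-K,K+K'+2]$ meets $\omega$. For $x\in\omega\cap I_j$ we then have $x<x(a_j)\le x+\delta$. By (S1), adding points to the right of $K+K'+1$ changes neither $\Phi(x)$ nor $\Phi(x(a_j))$, so we may assume hypothesis (b) of Proposition \ref{memory}. Hypothesis (a) holds for large $L$ by (A2). Therefore
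\[
|\Phi(x)-\Phi(x(a_j))|\le(1+2\|\varphi\|_\infty)\,\e .
\]
In view of \eqref{good}, the first term in \eqref{fact} differs by at most $M(1+2\|\varphi\|_\infty)\e+o(1)$ from
\[
\sum_j\bbE\big[V_j\,\Phi(x(a_j))\big],\qquad V_j=\sum_{x\in\omega\cap I_j}\bbE^\omega W_x .
\]
Here $V_j$ is a function of $\omega\cap(-\infty,\sup I_j]$, while $\Phi(x(a_j))$ is a function of $\omega\cap(a_j,\infty)$ with mean $\nu^L_t(\varphi)$. By the standard covariance inequality for bounded variables, their covariance is at most $4M\|\varphi\|_\infty\mix(L\delta/4)$ in absolute value. Let $L\to\infty$ and then $\e\to0$.
\end{proof}

\subsection{Convergence of the interval law}

We claim that
\begin{equation}\label{nuconv}
\nu^L_t\longrightarrow\mu^*_t\quad\text{weakly, for every }t>0 .
\end{equation}
Write $Y_t=Y^{x_0}_t$ and, for $s>0$,
\[
G_L(s,t)=\bbE e^{-s(Y_t-x_0)},\qquad \Lambda_L(s,t)=\bbE\big[\lambda_L(Y_t-x_0)e^{-s(Y_t-x_0)}\big].
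\]
When $Y_t=x$ is erased, it is replaced by $Y^x_t$. Apply the forward equation to the process restricted to a bounded interval, and let the interval grow. This gives, in time-integrated form,
\begin{equation}\label{forward}
\partial_tG_L(s,t)=-\bbE\sum_{x>x_0}W_x\big(1-e^{-s(Y^x_t-x)}\big),\qquad
W_x=\mathbf 1_{\{Y_t=x\}}\,\lambda_L(x-x_0)\,e^{-s(x-x_0)} .
\end{equation}
By Lemma \ref{short}(ii), $\sum_x\bbE^\omega W_x\le C/t$. The terms with $x>K$ contribute at most $Ct^{-1}(e^{-s(K-1)}+\bbP(x_0>1))$. So Lemma \ref{factor}, followed by $K\to\infty$, shows that the right-hand side of \eqref{forward} equals
\[
-(1-G_L(s,t))\,\Lambda_L(s,t)+o(1).
\]

By Lemmas \ref{short} and \ref{long} and by \eqref{good},
\begin{equation}\label{tails}
\nu^L_t((0,r])\le Ce^{-ct/r^\alpha},\qquad \limsup_{L\to\infty}\nu^L_t((r,\infty])\le2e^{-cr/\ell_t}.
\end{equation}
Also $|\partial_tG_L|\le C/t$. Hence every sequence $L\to\infty$ has a subsequence along which $\nu^L_t$ converges weakly, for all $t>0$, to a probability measure $\nu_t$ on $(0,\infty)$ which is weakly continuous in $t$. The first bound in \eqref{tails} ensures that $\Lambda_L$ converges as well. By dominated convergence in time, $(\nu_t)_{t>0}$ solves \eqref{eq} with rates $x^{-\alpha}$.

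By \eqref{tails}, $\nu_t$ has mean at least $c\ell_t$ and second moment at most $C\ell_t^2$. It follows that
\[
\int(1-e^{-sx})\,\nu_t(dx)=s\big(1+O(s\ell_t)\big)\int x\,\nu_t(dx).
\]
So, if $t_n\downarrow0$, the laws $\nu_{t_n}$ satisfy \eqref{dense} with $c_0=1$. By the uniqueness in Proposition \ref{propren}, the evolution of $\nu_{t_n}$ at time $t$ is $\nu_{t_n+t}$. Proposition \ref{conv} now gives $\nu_t=\lim_n\nu_{t_n+t}=\mu^*_t$. This proves \eqref{nuconv}.

\subsection{Convergence of the point process}

Fix $t>0$. By Lemma \ref{short}(iii), the number of points of $\zeta^L_t$ in a bounded interval is bounded in $L^2$, uniformly in $L$. So these processes are tight as random measures. Let $\zeta$ be a subsequential limit. It has finite intensity, and it is stationary because $\zeta^L_t$ is invariant under $L^{-1}\bbZ$. It is a.s.\ nonempty by Lemma \ref{long} and \eqref{good}. It is simple, because by (S2) and Lemma \ref{short} the expected number of points of $\zeta^L_t\cap[-K,K]$ followed by a domain of length at most $r$ is at most $C_{K,t}\,e^{-ct/r^\alpha}$.

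For $f\in C_c(\bbR^k)$ let $I_k(f)=\bbE\sum f(y_1,\dots,y_k)$, where the sum is over the $k$-tuples of consecutive points of $\zeta$. Such sums are vaguely continuous at simple configurations, and they are uniformly integrable along the subsequence. Apply Lemma \ref{factor} with
\[
W_x=\mathbf 1_{\{x\in\zeta^L_t\}}\,f(y_1,\dots,y_{k-1},x),
\]
where $y_1,\dots,y_{k-1}$ are the points of $\zeta^L_t$ which precede $x$. By (S2) and \eqref{nuconv}, for $\varphi\in C_c([0,\infty))$ we get
\[
I_{k+1}\big(f(y_1,\dots,y_k)\,\varphi(y_{k+1}-y_k)\big)=I_k(f)\,\mu^*_t(\varphi).
\]
By induction on $k$, the domain lengths are i.i.d.\ with law $\mu^*_t$ under the Palm distribution of $\zeta$. Hence $\zeta^L_t$ converges to $\Ren(\mu^*_t)$. Taking $t=1$ gives the first assertion of Theorem \ref{main}. The assertion on the density follows from the uniform integrability of the counts, the invariance of $\xi_t$ under integer shifts, and the fact that $\Ren(\mu^*)$ has intensity $n_*$.

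Finally, consider $0<t_1<\dots<t_k$. By Skorokhod's representation we may assume that $\zeta^L_{t_1}\to\zeta$ almost surely. Label the points from the origin. By the Markov property, we may continue all the processes after time $t_1$ with the same marks for equally labeled points, using the rates $d^{-\alpha}$ for $\zeta$.

To the left of any bounded interval there is a.s.\ a point $y$ of $\zeta$ with no mark in $[t_1,t_k]\times(0,2Ad_y^{-\alpha}]$. It survives until time $t_k$, and so does the corresponding point of $\zeta^L$ for large $L$. Between $y$ and the right end of the interval there are finitely many points, relevant marks and possible values of the rates. These rates converge, and a.s.\ no mark lies exactly at a limiting value. So for large $L$ the same labels are erased at the same times in $\zeta^L$ and in the limit process. This proves the joint convergence. \qed

\appendix

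\section{Proof of Corollary \ref{smol}}\label{appsmol}

For $K(x,y)=\lambda(x)+\lambda(y)$, equation \eqref{smoleq} reads
\[
\partial_\theta\int(1-e^{-sx})\,df_\theta=-\int(1-e^{-sx})\,df_\theta\int(1-e^{-sx})\lambda\,df_\theta .
\]
Letting $s\to\infty$ gives $\partial_\theta|f_\theta|=-|f_\theta|\int\lambda\,df_\theta$. Hence $f_\theta/|f_\theta|$ solves \eqref{eq} in the time $t=\int_0^\theta|f_{\theta'}|\,d\theta'$. By Proposition \ref{propren}, with $N$ as in \eqref{N},
\begin{equation}\label{timechange}
f_\theta=N(t)\,\mu_t,\qquad \theta=\int_0^t\frac{d\s}{N(\s)} .
\end{equation}
Conversely, \eqref{timechange} defines a solution for all $\theta\ge0$, since $0<N\le1$.

By \eqref{profile}, $N$ is regularly varying with index $-c_0/\alpha$. Karamata's theorem then gives $\theta\sim t/((1+c_0/\alpha)N(t))$. So $r(\theta)=\ell_{t(\theta)}$ is regularly varying with index $1/(\alpha+c_0)$, and the convergence follows from Theorem \ref{renewal}(i). If $\mu$ has finite mean $m$, then $N(t)\sim n_*m/\ell_t$, which yields the stated asymptotics.

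Let now $\lambda(x)=x^{-\alpha}$. By Lemma \ref{short}(ii), $\int\lambda\,d\mu^*<\infty$. By Theorem \ref{renewal}(ii) and \eqref{timechange}, the solution started from $\mu^*$ is self-similar. If another self-similar solution has a profile $\varpi$ with finite mean, the convergence just proved shows that a family of dilations of $\varpi$ converges to $\mu^*_{\alpha,1}$. Both are probability measures on $(0,\infty)$, so $\varpi$ is a dilation of $\mu^*_{\alpha,1}$. \qed

\end{document}
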